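\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\dd}{i\partial\bar\partial}
\newcommand{\ome}{\omega_{\mathrm e}}
\newcommand{\omf}{\omega_{\mathrm{fl}}}
\newcommand{\omk}{\omega_{\mathrm{SK}}}
\newcommand{\wsf}{w^{\mathrm{sf}}}
\newcommand{\wm}{w^{\mathrm{mod}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}

\title{Local models of collapsing hyperk\"ahler metrics\\ at arbitrary singular fibers}
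\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that near any singular fiber of a holomorphic Lagrangian fibration, in any dimension, a hyperk\"ahler metric with small fibers agrees with a local model up to an exponentially small error. The model is obtained from the special K\"ahler structure of the base by an envelope construction. We also bound the curvature by a power of the collapsing parameter. Both results apply to compact hyperk\"ahler manifolds and to Hitchin systems. As an application, we show that the cycles fixed by the local holonomy of the flat symplectic connection generate approximate isometries.
\end{abstract}

\section{Introduction}

An algebraic integrable system induces a special K\"ahler structure on the regular part of its base. The c-map turns this structure into a hyperk\"ahler metric on the union of the smooth fibers~\cite{Freed}. This \emph{semi-flat} metric does not extend across singular fibers. Smooth hyperk\"ahler metrics with small fibers nevertheless exist in many cases, and they are the subject of this article.

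A \emph{Lagrangian fibration} is a proper surjective holomorphic map $\pi\colon X\to B$ with connected fibers. Here $B\subset\C^n$ is a ball with Euclidean K\"ahler form $\ome$, and $X$ is a complex manifold of dimension $2n$ with a holomorphic symplectic form $\sigma$ vanishing on the smooth fibers. We fix a K\"ahler class $\kappa\in H^2(X;\R)$ whose restriction to a smooth fiber is a real multiple of an integral class. We also fix a hypersurface $D=\{s=0\}$ containing the critical values of $\pi$, and put $B^\circ=B\setminus D$ and $X^\circ=\pi^{-1}(B^\circ)$. \emph{Nothing is assumed about the singular fibers.}

For a K\"ahler form $\om$, let $\|\sigma\|_\om$ be the pointwise operator norm of $\sigma\colon T^{1,0}X\to (T^{1,0}X)^*$. We call $\om$ \emph{compatible} if this map is an isometry. Equivalently, $(\om,\operatorname{Re}\sigma,\operatorname{Im}\sigma)$ is a hyperk\"ahler structure.

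\begin{defn}\label{def:family}
A \emph{collapsing family} is a family of compatible K\"ahler forms $\om_\e$ on $X$, $0<\e\le\e_0$, such that $[\om_\e]=\e\kappa$ and, over each compact subset of $B$,
\begin{equation}\label{eq:lip}
\pi^*\ome\le C\e\,\om_\e
\end{equation}
with $C$ independent of $\e$.
\end{defn}

For the rescaled metrics $\e\om_\e$, the smooth fibers have volume of order $\e^{2n}$, and~\eqref{eq:lip} says that $\pi$ is uniformly Lipschitz. The Ricci-flat metrics on a compact hyperk\"ahler manifold with a Lagrangian fibration give collapsing families. So does Hitchin's metric for large Higgs fields; see Section~\ref{sec:examples}.

Callies and Haydys~\cite{CH} found the local models of special K\"ahler singularities for $n=1$, motivated by the information these carry about the fibration near a singular fiber. Higher-dimensional bases are studied in~\cite{TZ,HWX}. We ask the corresponding question on the total space: is there a local model for $\om_\e$ near a singular fiber, and is it determined by the special K\"ahler structure and the germ of the fibration?

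Over $B^\circ$, collapsing Ricci-flat metrics are well understood~\cite{To,GTZ,HT}. For Hitchin systems they approach the semi-flat metric exponentially fast~\cite{Fre,Mo}, as predicted in~\cite{GMN}. Near singular fibers, Gross and Wilson~\cite{GW} proved that the metric of an elliptic K3 surface with nodal fibers is exponentially close to the Ooguri--Vafa metric. Chen, Viaclovsky, and Zhang~\cite{CVZ} described the bubbles at all Kodaira fibers. Both works glue explicit models for every singular fiber. For $n>1$ there are generalized Ooguri--Vafa models~\cite{FZ} and results along strata of the $\mathrm{SL}_2$ Hitchin discriminant~\cite{HHL}. However, the singular fibers in higher codimension are not classified, so there is no list of models to glue.

We now describe a model which needs no such list. In Section~\ref{sec:sf} we write the semi-flat metric as $\e(\om_0+\dd\wsf_\e)$. Here $\om_0\in\kappa$ is a fixed K\"ahler form on $X$, and $\wsf_\e$ is a function on $X^\circ$. After a linear change of coordinates, any point of $B$ is the center of a polydisc $P=\Delta\times P'\Subset B$, with $\Delta\subset\C$, such that $\Sigma:=\partial\Delta\times\overline{P'}$ does not meet $D$. On $\pi^{-1}(P)$ put
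\begin{equation}\label{eq:model}
\wm_\e:=\sup\Bigl\{v\ :\ \om:=\e(\om_0+\dd v)>0,\quad \|\sigma\|_\om\le 1,\quad v\le\wsf_\e\text{ on }\pi^{-1}(\Sigma)\Bigr\},
\end{equation}
where $v$ runs over smooth functions on $\pi^{-1}(\overline P)$. By a \emph{Hamiltonian translation} we mean the time-one flow of the $\sigma$-Hamiltonian vector field of a holomorphic function on $B$. Such maps preserve both $\pi$ and $\sigma$.

\begin{thm}\label{thm:model}
Let $\om_\e$ be a collapsing family.
\begin{enumerate}
\item There are Hamiltonian translations $\Phi_\e$ and functions $w_\e\in C^\infty(X)$ such that $\Phi_\e^*\om_\e=\e(\om_0+\dd w_\e)$ and, for each $P$ as above and all small $\e$,
\[
|w_\e-\wm_\e|\le Ce^{-c/\e}\qquad\text{on }\pi^{-1}(P),
\]
where $c,C>0$ do not depend on $\e$.
\item If $\om'_\e$ is another collapsing family for the same $(X,\pi,\sigma,\kappa)$, there are Hamiltonian translations $\Psi_\e$ with the following property. Over each compact subset of $B$ there is $c>0$ such that, for all $k\ge0$ and all small $\e$,
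\[
\bigl|\nabla^k(\Psi_\e^*\om'_\e-\om_\e)\bigr|\le C_k\,e^{-c/\e}.
\]
Here the norm and the covariant derivative are those of $\om_\e$.
\end{enumerate}
\end{thm}

Thus, if two compact hyperk\"ahler manifolds or Hitchin systems contain isomorphic germs $(X,\pi,\sigma,\kappa)$, their metrics agree near the central fiber up to $O(e^{-c/\e})$ with all derivatives. The estimate holds on the singular fibers themselves. It rests on the following a priori bound.

\begin{thm}\label{thm:poly}
In the notation of Theorem~\ref{thm:model}, for each compact subset of $B$ and each $k$ there is $N$ such that, over this subset and for all small $\e$,
\[
\e^{N}\om_0\le\Phi_\e^*\om_\e\le\e^{-N}\om_0,\qquad \|w_\e\|_{C^k(\om_0)}\le\e^{-N},\qquad |\nabla^k\mathrm{Rm}(\om_\e)|\le\e^{-N}.
\]
\end{thm}

For comparison, Yau's second order estimate in the compact case gives a bound of the form $\exp(C\e^{-2})$, which is too weak for Theorem~\ref{thm:model}.

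Let $\Lambda\subset T^*B^\circ$ be the lattice of periods. Its monodromy is the holonomy of the flat symplectic connection of the special K\"ahler structure. Theorem~\ref{thm:model} shows how this holonomy is reflected in the metric.

\begin{cor}\label{cor:hol}
Let $\Lambda_0\subset\Lambda$ be the sublattice fixed by the holonomy over $B^\circ$. Then the torus $\mathbb T_0=(\Lambda_0\otimes\R)/\Lambda_0$ acts on all of $X$, preserving $\pi$ and $\sigma$. For any collapsing family, over compact subsets of $B$,
\[
\sup_{t\in\mathbb T_0}\bigl|\nabla^k(t^*\om_\e-\om_\e)\bigr|\le C_k\,e^{-c/\e}.
\]
\end{cor}

Section~\ref{sec:proofs} contains the proofs, as well as a product formula for the Ricci-flat metrics on Hilbert schemes of elliptic K3 surfaces.

It may look odd that~\eqref{eq:model} prescribes data only on $\Sigma$. For $n>1$ the rest of $\partial P$ meets $D$, and there we have no information. The explanation is that the hyperk\"ahler equation is overdetermined. It implies a maximum principle on the preimage of every curve in $B$ (Lemma~\ref{lem:max}). Each point of $D$, however degenerate its fiber, lies on a disc whose boundary is in $B^\circ$.

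\section{Preliminaries}

In this section we normalize K\"ahler forms and their potentials.

\paragraph{Conventions.}
We put $e\wedge f=e\otimes f-f\otimes e$, which differs from~\cite{CH} by a factor of two. Both $\partial_z$ and $dz$ have unit length for $\frac i2dz\wedge d\bar z$. Functions on $B$ are identified with their pull-backs to $X$. We write $X_b=\pi^{-1}(b)$ and $V=\int_{X_b}\kappa^n$. The notation $A\lesssim A'$ means $A\le CA'$ for small $\e$, where $C$ is independent of $\e$ and uniform over compact subsets of the part of the base under consideration.
\medskip

A holomorphic 1-form $\eta$ on $B$ defines a vertical vector field $\xi_\eta$ by $\iota_{\xi_\eta}\sigma=\pi^*\eta$. Its time-one flow $\Phi_\eta$ acts on the smooth fibers, which are complex tori, by translations. It satisfies $\Phi_\eta^*\sigma=\sigma+\pi^*d\eta$. Hamiltonian translations are those with $d\eta=0$. The lattice $\Lambda$ consists of the local forms $\eta$ with $\Phi_\eta=\mathrm{id}$.

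Let $\om$ be compatible. Then $\om^{2n}$ is a universal multiple of $\sigma^n\wedge\bar\sigma^n$, so $\om$ is Ricci-flat. Moreover, $|\xi_\eta|_\om=|\pi^*\eta|_\om$. At a point of $X^\circ$, any unitary basis $f_1,\dots,f_n$ of $\pi^*T^*B$ extends to a coframe such that
\begin{equation}\label{eq:frame}
\om=\frac i2\sum_j\bigl(e_j\wedge\bar e_j+f_j\wedge\bar f_j\bigr),\qquad \sigma=\sum_je_j\wedge f_j .
\end{equation}

For a K\"ahler form $\om\in\kappa$, the current $A(\om):=\pi_*(\sigma\wedge\om^n)$ is closed and of type $(2,0)$. Hence it is a closed holomorphic 2-form on $B$. We have
\begin{equation}\label{eq:A}
A(\om+\dd f)=A(\om),\qquad A(\Phi_\eta^*\om)=A(\om)-V\,d\eta .
\end{equation}
The first identity holds because the difference is $\dd$ of a current of type $(1,-1)$. We call $\om$ \emph{admissible} if $A(\om)=0$. By~\eqref{eq:A}, every K\"ahler form in $\kappa$ has an admissible translate. By~\eqref{eq:frame}, multiples of compatible forms are admissible.

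The next lemma is a version of the $\partial\bar\partial$-lemma of~\cite{GTZ} and of Matsushita's isomorphism~\cite{Ma05}.

\begin{lem}\label{lem:class}
If $\om,\om'\in\kappa$ are admissible K\"ahler forms, there is a Hamiltonian translation $\Phi$ such that $\Phi^*\om'-\om\in\dd C^\infty(X)$.
\end{lem}

\begin{proof}
We use the theorem of Takegoshi~\cite{Ta}: for a proper surjective map $\pi$ from a connected K\"ahler manifold $X$, the sheaves $R^q\pi_*K_X$ are torsion-free. Here $K_X$ is trivial and $B$ is Stein. Hence a $\bar\partial$-closed $(0,1)$-form $\gamma$ on $X$ is $\bar\partial$-exact as soon as its restrictions to the smooth fibers are.

The current $J(\gamma):=\pi_*(\gamma\wedge\sigma\wedge\om'^{\,n-1})$ is $\bar\partial$-closed of type $(1,0)$, so it is a holomorphic 1-form on $B$. For $b\in B^\circ$ and a lift $\tilde u$ of $u\in T_bB$ we have
\[
J(\gamma)(u)=\pm\int_{X_b}\gamma\wedge\iota_{\tilde u}\sigma\wedge\om'^{\,n-1}.
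\]
The forms $\iota_{\tilde u}\sigma$ restrict to all holomorphic 1-forms on $X_b$. Therefore $J(\gamma)$ vanishes at $b$ if and only if $\gamma|_{X_b}$ is $\bar\partial$-exact. The same formula gives $J(\iota_{\xi_\eta}\om')=\pm\frac Vn\eta$.

Write $\om-\om'=d\beta$ with $\beta$ real, and choose $\eta$ with $J(\iota_{\xi_\eta}\om')=J(\beta^{0,1})$. Then $\Phi_\eta^*\om'-\om'=d\beta'$, where $\beta'$ is real and $\beta'^{\,0,1}=\int_0^1\Phi_{t\eta}^*\iota_{\xi_\eta}\om'\,dt$. Translations act trivially on $H^{0,1}(X_b)$, so $(\beta'-\beta)^{0,1}=\bar\partial f$ for some $f$. Hence $\Phi_\eta^*\om'-\om=\dd(2\operatorname{Im}f)$. Finally, $d\eta=0$ by~\eqref{eq:A}.
\end{proof}

From now on, fix an admissible K\"ahler form $\om_0\in\kappa$. Since $B$ is a ball, there are plurisubharmonic functions $K$ and $K_0$ on $B$, smooth on $B^\circ$, such that
\[
\dd K=\frac n{4V}\,\pi_*(\om_0^{n-1}\wedge\sigma\wedge\bar\sigma),\qquad \dd K_0=\frac{\pi_*(\om_0^{n+1})}{(n+1)V}.
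\]
For a function $w$ put $\alpha=\om_0+\dd w$, and consider the fiberwise Monge--Amp\`ere energy
\[
E(w):=\frac1{(n+1)V}\,\pi_*\Bigl(w\sum_{j=0}^n\alpha^j\wedge\om_0^{n-j}\Bigr).
\]
It satisfies $(n+1)V\,\dd E(w)=\pi_*(\alpha^{n+1}-\om_0^{n+1})$. If $\alpha$ and $\alpha'=\om_0+\dd w'$ are positive on a smooth fiber $X_b$, the standard cocycle formula expresses $E(w')-E(w)$ at $b$ as an average of $w'-w$. Thus
\begin{equation}\label{eq:cocycle}
\min_{X_b}(w'-w)\le E(w')(b)-E(w)(b)\le\max_{X_b}(w'-w).
\end{equation}

\begin{lem}\label{lem:energy}
If $\e\alpha$ is compatible over an open subset of $B$, then on this subset
\[
\pi_*(\alpha^{n+1})=(n+1)V\e^{-2}\,\dd K.
\]
In particular, $E(w)-\e^{-2}K+K_0$ is pluriharmonic.
\end{lem}

\begin{proof}
Neither side charges $D$, because $\pi^{-1}(D)$ has measure zero. So it suffices to restrict both sides to a disc in $B^\circ$. Choose~\eqref{eq:frame} for $\om=\e\alpha$ so that $f_2,\dots,f_n$ vanish on the preimage $Y$ of this disc. On $Y$ we have $\sigma=e_1\wedge f_1$, which gives
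\[
\om^{n+1}=\tfrac14n(n+1)\,\om^{n-1}\wedge\sigma\wedge\bar\sigma .
\]
Moreover, $\pi_*(\alpha^{n-1}\wedge\sigma\wedge\bar\sigma)$ does not depend on $w$. Indeed, it changes by $\dd$ of the fiber integral of a form divisible by $\sigma$, and $\sigma$ vanishes on the fibers.
\end{proof}

Let $\om_\e$ be a collapsing family. By Lemma~\ref{lem:class}, after applying Hamiltonian translations, which preserve~\eqref{eq:lip}, we have $\om_\e=\e(\om_0+\dd w_\e)$. By Lemma~\ref{lem:energy}, we can subtract a pluriharmonic function on $B$ from $w_\e$ so that
\begin{equation}\label{eq:norm}
E(w_\e)=\e^{-2}K-K_0 .
\end{equation}
This defines $\Phi_\e$ and $w_\e$ in Theorems~\ref{thm:model} and~\ref{thm:poly}. By~\eqref{eq:cocycle}, each $E(w_\e)$ is locally bounded on $B$. Using~\eqref{eq:norm} for two values of $\e$, we see that $K$ and $K_0$ are locally bounded.

\section{Models of collapsing hyperk\"ahler metrics}

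\subsection{Smooth fibers}\label{sec:sf}

Over a small ball $U\subset B^\circ$, a Lagrangian section identifies $\pi^{-1}(U)$ with $T^*U/\Lambda$. Choose a basis of $\Lambda\otimes\R$ which is symplectic for $\kappa$. It has the form $da_j,\ \sum_l\tau_{jl}\,da_l$, where $(a_j)$ are special holomorphic coordinates, $\tau$ is symmetric, and $G:=\operatorname{Im}\tau>0$; see~\cite{Freed}. Write covectors as $\sum p_j\,da_j$, where $p=y+\tau x$ with $x,y\in\R^n$. Put
\[
\omk=\frac i2\sum G_{jl}\,da_j\wedge d\bar a_l,\qquad \alpha^{\mathrm{sf}}_\e=\sum dy_j\wedge dx_j+\e^{-2}\pi^*\omk .
\]
The forms $\vartheta=dy+\tau\,dx$ are of type $(1,0)$, and
\[
\sigma=\sum\vartheta_j\wedge da_j,\qquad \sum dy_j\wedge dx_j=\frac i2\sum(G^{-1})_{jl}\,\vartheta_j\wedge\bar\vartheta_l .
\]
Hence $\e\alpha_\e^{\mathrm{sf}}$ is compatible. This is the semi-flat metric.

The form $\alpha_\e^{\mathrm{sf}}$ is invariant under the torus $\mathbb T=(\Lambda\otimes\R)/\Lambda$. It restricts on each fiber to the flat form $\omf$ in the class $\kappa$, and
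\begin{equation}\label{eq:dual}
|\eta|_{\omk}=|\xi_\eta|_{\omf}.
\end{equation}
The dilation $p\mapsto\e p$ shows that $\e^2\alpha_\e^{\mathrm{sf}}$ is locally isometric to $\alpha_1^{\mathrm{sf}}$. Therefore the curvature of $\alpha_\e^{\mathrm{sf}}$ is $O(\e^2)$.

By Lemma~\ref{lem:class}, we can choose the section so that $\alpha_\e^{\mathrm{sf}}-\om_0$ is $\dd$-exact for all $\e$. Lemma~\ref{lem:energy} then shows that $\dd K=\omk$, so $K$ is a potential of the special K\"ahler metric. Define $\rho\in C^\infty(X^\circ)$ by requiring that $\om_0+\dd\rho$ restrict to $\omf$ on each fiber and that $E(\rho)=-K_0$. Put
\[
\wsf_\e:=\rho+\e^{-2}K .
\]
Then $\wsf_\e$ satisfies~\eqref{eq:norm}. It differs from a local potential of $\alpha_\e^{\mathrm{sf}}$ by a function on $U$, which is pluriharmonic by Lemma~\ref{lem:energy}. Thus $\alpha_\e^{\mathrm{sf}}=\om_0+\dd\wsf_\e$.

\subsection{Singular fibers}

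The definition~\eqref{eq:model} is now complete. For $n=1$ the condition $\|\sigma\|_\om\le1$ reads $\om^2\ge\frac12\sigma\wedge\bar\sigma$, and~\eqref{eq:model} is Perron's formula for the complex Monge--Amp\`ere equation. In general, the following lemma plays the role of the comparison principle. It combines the hyperk\"ahler Wirtinger inequality, cf.~\cite{Ve}, with an argument familiar from the theory of $q$-plurisubharmonic functions, cf.~\cite{Sl}.

\begin{lem}\label{lem:max}
Over an open subset of $B^\circ$, let $\om$ be compatible and let $\om'=\om+\dd f$ be K\"ahler with $\|\sigma\|_{\om'}\le1$. Then $M(b):=\max_{X_b}f$ is plurisubharmonic.
\end{lem}

\begin{proof}
The function $M$ is continuous. Suppose it is not subharmonic on some line with coordinate $t$. Then there are a disc in this line, a harmonic function $h$, and $\theta>0$ such that $M-h+\theta|t|^2$ has an interior maximum. Hence $f-h+\theta|t|^2$ has a local maximum at some point $x$ of the preimage $Y$ of the disc. This gives
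\[
\om'\le\om-\theta\, i\,dt\wedge d\bar t\qquad\text{on }T_xY .
\]
Choose~\eqref{eq:frame} for $\om$ so that $f_2,\dots,f_n$ vanish on $T_xY$. The vectors $u_1,u_2$ dual to $e_1,f_1$ lie in $T_xY$, and $dt(u_2)\ne0$. Hence $|u_1|_{\om'}\le1$ and $|u_2|_{\om'}<1$. Since $\sigma(u_1,u_2)=1$, this contradicts $\|\sigma\|_{\om'}\le1$.
\end{proof}

\subsection{Examples of collapsing families}\label{sec:examples}

\paragraph{Compact hyperk\"ahler manifolds.}
Let $\pi\colon\overline X\to\overline B$ be a Lagrangian fibration of a compact irreducible hyperk\"ahler manifold over a smooth base. Let $\kappa$ be a K\"ahler class on $\overline X$ and $\om_{\overline B}$ a K\"ahler form on $\overline B$. The restriction map from $H^2(\overline X;\R)$ to a smooth fiber has rank one~\cite{Ma16}, so $\kappa$ satisfies our standing assumption.

Let $\tilde\om_t$ be the Ricci-flat form in the class $\pi^*[\om_{\overline B}]+t\kappa$. By~\cite[Lemma~3.1]{To}, we have $\tilde\om_t\ge c\,\pi^*\om_{\overline B}$ for $0<t\le1$. Since $\sigma$ is parallel and the holonomy is irreducible, $c_t\tilde\om_t$ is compatible for a unique $c_t>0$. The volume of $\tilde\om_t$ is comparable to $t^n$, so $c_t$ is comparable to $t^{-1/2}$. Put $\e=c_tt$, which takes all small positive values, and $\om_\e=c_t\tilde\om_t$. Then $\e\om_\e$ is comparable to $\tilde\om_t$. Hence $\om_\e$ is a collapsing family over any coordinate ball in $\overline B$.

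\paragraph{Hitchin systems.}
Let $\om$ be the K\"ahler form of Hitchin's metric~\cite{Hi} on the moduli space of stable Higgs bundles $(\mathcal E,\varphi)$ of coprime rank and degree on a compact curve of genus at least two. Its class is a multiple of an integral class. The map $m_t(\mathcal E,\varphi)=(\mathcal E,t\varphi)$ multiplies $\sigma$ by $t$. Hence $\om_\e:=\e\,m_{1/\e}^*\om$ is compatible and has class $\e[\om]$.

To check~\eqref{eq:lip}, use as coordinates on the base the linear functionals $f$ of the $\tr\varphi^j$. We have $|df|_\om\lesssim\sup|\varphi|^{j-1}$. By Simpson's estimate~\cite{Si}, $\sup|\varphi|\le C(1+\lambda)$, where $\lambda$ is the largest norm of an eigenvalue of $\varphi$. Since $f=\e^jm_{1/\e}^*f$, over compact subsets of the base we obtain
\[
|df|^2_{\om_\e}\lesssim\e^{2j-1}\e^{-2(j-1)}=\e .
\]

\section{Proofs of the main results and some corollaries}\label{sec:proofs}

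Throughout this section $\om_\e=\e\alpha$ and $\alpha=\om_0+\dd w$, where $w=w_\e$ satisfies~\eqref{eq:norm}. By~\eqref{eq:lip},
\begin{equation}\label{eq:lip2}
\pi^*\ome\lesssim\e^2\alpha\le\alpha .
\end{equation}
Shrinking $B$ slightly and rescaling $s$, we may assume that $L:=-\log|s|\ge1$. Volumes in $X$ are measured with $\om_0$. There are $N_0\ge1$ and $c_0>0$ such that
\begin{equation}\label{eq:loj}
|s|^{N_0}|\eta|_{\ome}\lesssim|\pi^*\eta|_{\om_0}\lesssim|\eta|_{\ome},\qquad e^{c_0L}\in L^1_{\mathrm{loc}}(X).
\end{equation}
The lower bound follows from the Nullstellensatz applied to the maximal minors of $d\pi$. The integrability holds for a small negative power of any nonzero holomorphic function.

We begin with an estimate on a single abelian variety. The reduction to convex functions is also a basic device in~\cite{Li}.

\begin{lem}\label{lem:torus}
Let $b\in B^\circ$, and let $d$ be the diameter of $(X_b,\omf)$. If $0\le\omf+\dd\phi\le F\omf$ on $X_b$ with $F\ge2$, then
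\[
\osc\phi\le C(d^2+\log F),
\]
where $C$ does not depend on $b$.
\end{lem}

\begin{proof}
After passing to a cover of bounded degree and rescaling by a fixed constant, we may assume that the polarization is principal. Then the torus is $\C^n/(\Z^n+\tau\Z^n)$ with $\tau$ in Siegel's fundamental domain, and $\omf=\dd(q^tG^{-1}q)$, where $q=\operatorname{Im}p$ and $G=\operatorname{Im}\tau$. Let $G_0$ be the diagonal part of $G$. Reduction theory~\cite[Ch.~V]{Ig} gives
\[
G\ge cG_0\ge c'\,\mathrm{Id},\qquad |G_{jl}|\le G_{jj},
\]
with $c,c'>0$ depending only on $n$. In particular, $G_0^{-1}G$ has bounded entries and its determinant is bounded below, so its inverse is bounded. The torus projects onto $\R^n/\Z^n$ with the metric $G$ by a Riemannian submersion. Hence $G_{jj}\le Cd^2$.

Put $\phi^*(q)=\max_{\operatorname{Re}p}\phi$. This function is periodic with respect to $G\Z^n$, and $\phi^*+q^tG^{-1}q$ is convex. Along the $j$th column of $G$, the function $\phi^*$ has period $1$ and second derivative at least $-2G_{jj}$. Therefore $|(G\nabla\phi^*)_j|\le2G_{jj}$ almost everywhere. This yields
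\[
|\nabla\phi^*|\le C,\qquad \osc\phi^*\le Cd^2 .
\]

Let $p_0$ be a minimum point of $\phi$, and $q_0=\operatorname{Im}p_0$. The function $u=\phi+(q-q_0)^tG^{-1}(q-q_0)$ is plurisubharmonic, so $m(r):=\max_{|p-p_0|\le r}u$ is convex in $\log r$. We have $m(\sqrt n)\ge\phi^*(q_0)$ and $m(2\sqrt n)\le\phi^*(q_0)+C$. Hence
\[
m(r)\ge\phi^*(q_0)-C-C\log(1/r)\qquad\text{for }r\le1 .
\]
On the other hand, $u-u(p_0)$ is nonnegative and subharmonic, vanishes at $p_0$, and has Laplacian at most $CF$. Its mean over the ball of radius $2r$ is at most $CFr^2$, so $m(r)\le\min\phi+CFr^2$. Taking $r=F^{-1/2}$ gives $\min\phi\ge\phi^*(q_0)-C\log F$. Since $\max\phi=\max\phi^*$, the claim follows.
\end{proof}

\begin{lem}\label{lem:log}
On $X^\circ$ we have $|w-\e^{-2}K|\lesssim L$, uniformly over compact subsets of $B$. Moreover, $\omk\lesssim|s|^{-2N_0}\ome$.
\end{lem}

\begin{proof}
We first bound the diameter of $(X_b,\omf)$. By the Schwarz lemma for the Siegel domain, a holomorphic curve $\tau(\zeta)$ defined on the upper half-plane satisfies
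\[
\|G^{-1/2}\tau'G^{-1/2}\|_{\mathrm{op}}\le1/\operatorname{Im}\zeta .
\]
The left hand side is the logarithmic rate of change of the flat metric $|y+\tau x|^2_{G^{-1}}$ on $\Lambda\otimes\R$. Thus parallel transport along a path of Kobayashi length $\ell$ in $B^\circ$ distorts this metric by a factor of at most $e^\ell$.

Take a log resolution of $(B,D)$. Over a compact subset of $B$, it is covered by finitely many half-size polydiscs of charts in which $B^\circ$ is $(\Delta^*)^j\times\Delta^{n-j}$. In such a chart, move $z_1,\dots,z_j$ radially and simultaneously to the circles $|z_i|=\frac12$. The Kobayashi metric of a product is the maximum of the metrics of the factors, and $|s|\lesssim|z_i|$ for $i\le j$. Hence this path has length at most $\log L+C$. We conclude:
\begin{equation}\label{eq:distort}
\parbox{0.8\textwidth}{each $b$ is joined to a fixed compact subset of $B^\circ$ by a path along which the flat metrics are distorted by a factor $\lesssim L(b)$.}
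\end{equation}
In particular, $d^2\lesssim L$.

Next, $\omf$ is the average of $\om_0|_{X_b}$ over translations. So~\eqref{eq:loj} gives
\[
|s|^{2N_0}|\eta|^2\lesssim|\xi_\eta|^2_{\omf},\qquad |\xi_\eta|^2_{\om_0}\lesssim|\eta|^2 .
\]
The first inequality and~\eqref{eq:dual} yield the bound for $\omk$. By compatibility and~\eqref{eq:lip},
\[
|\xi_\eta|_\alpha^2=\e^{-1}|\pi^*\eta|^2_{\om_\e}\lesssim|\eta|^2 .
\]
Hence on $X_b$ both $\om_0=\omf-\dd\rho$ and $\alpha=\omf+\dd(w-\rho)$ are at most $C|s|^{-2N_0}\omf$. Applying Lemma~\ref{lem:torus} to $-\rho$ and to $w-\rho$, we obtain $\osc_{X_b}w\lesssim L$. By~\eqref{eq:cocycle}, $|w-E(w)|\lesssim L$. It remains to use~\eqref{eq:norm} and the boundedness of $K_0$.
\end{proof}

We also need the following local form of Yau's Schwarz lemma.

\begin{lem}\label{lem:schwarz}
Let $U'\Subset U\Subset B$ be concentric balls. Suppose that over $\overline U$ we have $\alpha\ge\beta+\dd\psi$, where $\psi$ is smooth and $\beta$ is a K\"ahler form whose curvature is bounded independently of $\e$. Then $\tr_\alpha\beta\le Ce^{C\osc\psi}$ over $U'$.
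\end{lem}

\begin{proof}
Put $t=\tr_\alpha\beta$ and $\Delta=\tr_\alpha\dd$. Since $\alpha$ is Ricci-flat, the Chern--Lu inequality gives $\Delta\log t\ge-At$, where $A$ depends only on the curvature bound. Also $\Delta\psi\le2n-t$. Let $U=\{|b-b_0|<R\}$ and $\chi=R^2-|b-b_0|^2$. By~\eqref{eq:lip2}, $\Delta\log\chi\ge-C\chi^{-2}$. Therefore $Q=\log(\chi^2t)-(A+1)\psi$ satisfies $\Delta Q\ge t-C\chi^{-2}$. At a maximum point of $Q$ we get $\chi^2t\le C$, and the claim follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:poly}}]
Let $K_r$ be the standard mollification of $K$ at the scale $r=\e^m$, where $m\ge2$ is fixed in Step~2. Put
\[
\psi=w-\e^{-2}K_r .
\]
The main point is to prove that $|\psi|\lesssim\log(1/\e)$ on all of $X$, including the singular fibers.

The function $K_r$ is smooth and plurisubharmonic, with $0\le K_r-K\lesssim1$ and $|\nabla K_r|\lesssim r^{-1}$. Put $\theta=1/(2N_0)$. If $|s(b)|\ge r^\theta$, then $\omk\lesssim r^{-1}\ome$ on the ball of radius $r$ around $b$, so $K_r(b)-K(b)\lesssim r$. With Lemma~\ref{lem:log}, this gives
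\begin{equation}\label{eq:psi}
-C(L+\e^{-2})\le\psi\le CL,\qquad\qquad \psi\ge-Cm\log(1/\e)\quad\text{where }|s|\ge r^\theta .
\end{equation}

\medskip\noindent
\textbf{Step 1: The upper bound.}
Consider a coordinate ball of radius $\delta=r\e^2$ around $x\in X$. On it, $w+C|z|^2$ is plurisubharmonic and $\e^{-2}K_r$ varies by $O(1)$. Hence $\psi(x)$ exceeds the mean of $\psi$ over this ball by at most $C$. By~\eqref{eq:loj} and Jensen's inequality, the mean of $L$ is $\lesssim\log(1/\delta)$. Thus $\psi(x)\le Cm\log(1/\e)$.

\medskip\noindent
\textbf{Step 2: The lower bound.}
We use the Alexandrov--Bakelman--Pucci argument in the form of~\cite{Bl,Sz}. Let $\{|b-b_0|<R\}\Subset B$, and put $h=(R^2-|b-b_0|^2)^{-1}$. Let $x_0$ be a minimum point of $\psi+h$ over this ball, and put $I=-\psi(x_0)$. Over any smaller ball we have $\psi\ge-I-C$. So it suffices to bound $I$, and we may assume that $I\ge h(x_0)$ and $I\ge 1$.

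Take a coordinate ball in $X$ of radius $\varrho=cI^{-2}$ centered at $x_0$. If $c$ is small, $h$ varies by at most $1$ on this ball, and $\dd h\lesssim I^3\pi^*\ome$. Fix $c_1>0$ with $c_1\dd|z|^2\le\om_0$, and put $v=\psi+h+c_1|z|^2$. Since $K_r$ is plurisubharmonic,~\eqref{eq:lip2} gives
\[
\dd v\le\alpha+\dd h\lesssim I^3\alpha .
\]

On the boundary of the ball, $v\ge v(0)+c_1\varrho^2$. Hence for each real linear function $l$ with $|\nabla l|<c_1\varrho$, the function $v-l$ attains its minimum in the interior. Let $\Gamma$ be the set of all these minimum points. Then $\nabla v(\Gamma)$ contains a ball of radius $c_1\varrho$. On $\Gamma$ we have $D^2v\ge0$ and $\psi\le-I+C$.

For a nonnegative real Hessian one has $\det D^2v\le C(\det v_{j\bar k})^2$, see~\cite{Bl}. Also $\alpha^{2n}\lesssim\e^{-2n}\om_0^{2n}$. Thus $\det D^2v\lesssim I^{12n}\e^{-4n}$ on $\Gamma$, and the area formula gives
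\begin{equation}\label{eq:abp}
\vol\Gamma\gtrsim\e^{4n}I^{-12n}\varrho^{4n}\gtrsim\e^{4n}I^{-20n}.
\end{equation}
The constants here do not depend on $m$.

Suppose $I\ge C'\e^{-2}$ with $C'$ large. Then~\eqref{eq:psi} gives $L\gtrsim I$ on $\Gamma$, so $\vol\Gamma\lesssim e^{-cI}$ by~\eqref{eq:loj}. But~\eqref{eq:abp} gives $\vol\Gamma\gtrsim I^{-22n}$, which is a contradiction for small $\e$. Therefore $I\lesssim\e^{-2}$, and $\vol\Gamma\gtrsim\e^{44n}$.

By~\eqref{eq:loj}, the set $\{|s|<r^\theta\}$ has volume $\lesssim\e^{c_0\theta m}$. Fix $m$ with $c_0\theta m>44n$. Then $\Gamma$ contains a point where $|s|\ge r^\theta$, and~\eqref{eq:psi} yields $I\lesssim\log(1/\e)$.

\medskip\noindent
\textbf{Step 3: The metric and its derivatives.}
We have $\alpha\ge\om_0+\dd\psi$ and $|\psi|\lesssim\log(1/\e)$. Lemma~\ref{lem:schwarz} gives $\tr_\alpha\om_0\le\e^{-N}$ for some $N$. The volume form of $\alpha$ is $\e^{-2n}$ times a fixed one. Hence, in a fixed finite set of charts, the eigenvalues of $\alpha$ lie in $[M^{-1},M]$, where $M$ is a power of $1/\e$.

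Calabi's third order estimate depends polynomially on $M$, cf.~\cite{SW}. To see this, let $\gamma$ be the tensor of Christoffel symbols of $\alpha$ in a chart. Put $S=|\gamma|^2_\alpha$ and $t=\sum|dz_j|_\alpha^2$. Since $\alpha$ is Ricci-flat, we have, with the usual normalization of its Laplacian,
\[
\Delta S=|\nabla\gamma|^2+|\bar\nabla\gamma|^2,\qquad \Delta t=\sum|\nabla dz_j|^2\gtrsim M^{-1}S .
\]
For a fixed cut-off function $\chi$, the first identity gives $\Delta(\chi^2S)\ge-CMS$. So $\chi^2S+C'M^2t$ is subharmonic for large $C'$, and $S\lesssim M^3$ where $\chi=1$.

Rescale balls of radius $M^{-C}$ to unit size and make a linear change of coordinates. Then $\alpha$ becomes $C^1$-close to the Euclidean metric. Elliptic regularity for the equation $\mathrm{Ric}(\alpha)=0$ bounds all its derivatives. In the original charts these bounds are powers of $1/\e$, and the curvature bounds follow. Finally, $|w|\lesssim\e^{-2}$ and $\tr_{\om_0}\dd w=\tr_{\om_0}\alpha-2n$, which gives the bounds on $w$.
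\end{proof}

The next statement supplies the boundary values on $\Sigma$. Estimates of this kind over $B^\circ$ appear in~\cite{GW,Fre,Mo}. We give a proof valid for all collapsing families.

\begin{prop}\label{prop:reg}
Over each compact subset of $B^\circ$ we have $|w-\wsf_\e|\le Ce^{-c/\e}$.
\end{prop}

\begin{proof}
We work over a small ball in $B^\circ$, which we shrink as needed. Put $\phi=w-\wsf_\e$. By Lemma~\ref{lem:log}, $|\phi|\lesssim1$. Lemma~\ref{lem:schwarz} with $\beta=\alpha_\e^{\mathrm{sf}}$ gives $\alpha_\e^{\mathrm{sf}}\lesssim\alpha$. The two forms have the same volume form, so they are uniformly equivalent.

For $t\in\mathbb T$ put $f=t^*\phi-\phi$. This function has mean zero on each fiber, and $\dd f=t^*\alpha-\alpha$. Since $t$ preserves $\sigma$, the forms $\alpha$ and $t^*\alpha$ have the same volume form. Hence
\[
\dd f\wedge\Theta=0,\qquad\text{where}\quad\Theta=\sum_{j=0}^{2n-1}\alpha^j\wedge(t^*\alpha)^{2n-1-j}.
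\]
The form $\Theta$ is closed and uniformly equivalent to $(\alpha^{\mathrm{sf}}_\e)^{2n-1}$. Multiply this equation by $\chi^2f$, where $\chi$ is a cut-off function on the base, and integrate by parts. Together with the Poincar\'e inequality on the tori $(X_b,\omf)$, this yields
\[
\int\chi^2f^2\lesssim\int\chi^2|df|^2_{\alpha_\e^{\mathrm{sf}}}\lesssim\int|d\chi|^2_{\alpha_\e^{\mathrm{sf}}}f^2\lesssim\e^2\int|d\chi|_{\ome}^2f^2 .
\]
All integrals are taken with respect to the fixed measure $\sigma^n\wedge\bar\sigma^n$.

Let $\mathcal I(R)$ be the integral of $f^2$ over the preimage of the concentric ball of radius $R$. For a large fixed $C'$, the last inequality gives $\mathcal I(R)\le\frac12\mathcal I(R+C'\e)$. We iterate this a number of times proportional to $1/\e$ and obtain $\mathcal I\lesssim e^{-c/\e}$ on a smaller ball. By Theorem~\ref{thm:poly}, the Lipschitz constant of $f$ is at most a power of $1/\e$. Hence $\sup|f|\lesssim e^{-c/\e}$ with a smaller $c$, uniformly in $t$.

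The torus $\mathbb T$ acts transitively on the fibers, so $\osc_{X_b}\phi\lesssim e^{-c/\e}$. Finally, $E(w)=E(\wsf_\e)$. By~\eqref{eq:cocycle}, $\phi$ has a zero on each fiber, which finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:model}}]
By Proposition~\ref{prop:reg}, we have $|w-\wsf_\e|\le\delta:=Ce^{-c/\e}$ over $\Sigma$. Hence $w-\delta$ is one of the functions in~\eqref{eq:model}, and $\wm_\e\ge w-\delta$.

Conversely, let $v$ be any function in~\eqref{eq:model}, and put $M(b)=\max_{X_b}(v-w)$. This function is bounded, and it is continuous on $\overline P\setminus D$. It is plurisubharmonic on $P\setminus D$ by Lemma~\ref{lem:max}, and $M\le\delta$ on $\Sigma$. Each disc $\Delta\times\{b'\}$ meets $D$ in a finite set, because its boundary is disjoint from $D$. Finite sets are removable for bounded subharmonic functions, so $M\le\delta$ on $P\setminus D$. Since $X^\circ$ is dense, $v\le w+\delta$ on all of $\pi^{-1}(P)$. This proves the first statement.

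For the second statement, normalize both families by Hamiltonian translations as in~\eqref{eq:norm}. Their potentials $w$ and $w'$ are close to the same function $\wm_\e$. Covering a compact subset of $B$ by finitely many polydiscs, we obtain $|w-w'|\lesssim e^{-c/\e}$. By Theorem~\ref{thm:poly} and interpolation, over a slightly smaller set we have
\[
\|w-w'\|_{C^k}\lesssim\|w-w'\|_{C^0}^{1/2}\,\|w-w'\|_{C^{2k}}^{1/2}\lesssim\e^{-N}e^{-c/(2\e)} .
\]
Passing from the norms and derivatives of $\om_0$ to those of $\om_\e$ costs only a further power of $1/\e$, again by Theorem~\ref{thm:poly}. Undoing the normalization of $\om_\e$ gives the claim, with $c/3$ in place of $c$.
\end{proof}

\begin{rem}
The metric can be recovered from the envelope itself. Mollify $\wm_\e$ in charts at the scale $e^{-c'/\e}$. By Theorems~\ref{thm:model} and~\ref{thm:poly}, the result differs from $w_\e$ in $C^k$ by at most $C_k(e^{(kc'-c)/\e}+\e^{-N}e^{-c'/\e})$. This is exponentially small if $0<kc'<c$.
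\end{rem}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:hol}}]
An element $\eta\in\Lambda_0$ is a closed holomorphic 1-form on $B^\circ$. By~\eqref{eq:dual} and~\eqref{eq:distort}, $|\eta|^2_{\omk}\lesssim L$. The coefficients of $\omk$ are locally integrable on $B$, hence so is $|\eta|^2_{\ome}/L$. The function $(|z|^2\log|z|^{-1})^{-1}$ is not integrable near $0\in\C$. Therefore the Laurent expansion of $\eta$ at a general point of $D$ has no negative terms. By Hartogs' theorem, $\eta$ extends to $B$. We have $\Phi_\eta=\mathrm{id}$ on $X^\circ$ and hence on $X$. Thus $\mathbb T_0$ acts on $X$ by Hamiltonian translations.

Average a K\"ahler form in $\kappa$ over $\mathbb T_0$, and let $\om_0$ be an admissible translate of the result. All translations commute, so $\om_0$ is $\mathbb T_0$-invariant. Then $\wsf_\e$ and $\wm_\e$ are invariant too. By Theorem~\ref{thm:model}, $|t^*w-w|\lesssim e^{-c/\e}$ uniformly in $t\in\mathbb T_0$. Interpolation as above proves the claim for $\Phi_\e^*\om_\e$. Since $\Phi_\e$ commutes with $\mathbb T_0$, it holds for $\om_\e$.
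\end{proof}

Theorem~\ref{thm:model} also compares Ricci-flat metrics on different compact manifolds. Let $S\to\mathbb P^1$ be an elliptic K3 surface with a K\"ahler class $\kappa_S$. The Hilbert scheme $S^{[m]}$ has a Lagrangian fibration over $\mathrm{Sym}^m\mathbb P^1=\mathbb P^m$. Let $\delta_m$ be the class of its exceptional divisor, with $\delta_1=0$. Fix $\lambda>0$ so small that $\kappa_m=\kappa_S-\lambda\delta_m$ is a K\"ahler class on $S^{[m]}$ for all $m\le n$. Denote by $\om_\e^{[m]}$ the corresponding family from Section~\ref{sec:examples}.

\begin{prop}
Let $b=m_1t_1+\dots+m_lt_l\in\mathrm{Sym}^n\mathbb P^1$, where the points $t_j$ are distinct. Over a neighborhood of $b$, and up to a Hamiltonian translation, $\om_\e^{[n]}$ differs from the product metric $\om_\e^{[m_1]}+\dots+\om_\e^{[m_l]}$ by $O(e^{-c/\e})$ with all derivatives. This holds whatever the Kodaira types of the fibers over the $t_j$ are.
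\end{prop}

\begin{proof}
Near $b$, the fibration of $S^{[n]}$ is isomorphic to the product of the fibrations of the $S^{[m_j]}$ near the points $m_jt_j$. This isomorphism preserves the symplectic forms and takes $\kappa_n$ to $\sum\kappa_{m_j}$. A product of collapsing families is a collapsing family, so Theorem~\ref{thm:model} applies.
\end{proof}

\begin{rem}
The error term in Theorem~\ref{thm:model} has the right form. Over a small disc near the discriminant, the Ooguri--Vafa and semi-flat metrics are two collapsing families which differ by terms of size $e^{-c/\e}$, up to powers of $\e$; see~\cite{GW}.

Two questions remain open here. First, the envelope~\eqref{eq:model} is defined for every Lagrangian fibration, but we show that it approximates a hyperk\"ahler potential only when a collapsing family exists. We do not prove that every germ carries such a family. Second, our proof gives no useful value for the exponent $N$ in Theorem~\ref{thm:poly}. One would like to read off the best exponent from the singularity of the special K\"ahler structure.
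\end{rem}

\end{document}
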